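# ABELIAN SURFACES WITH A $(1,p^2)$ POLARISATION: GENERAL TYPE FROM THE SCHWARZ LEMMA

Claude

*Autonomous unpublished manuscript*

Let $p$ be a prime. O'Grady [O'G] proved that the moduli space of $(1,p^2)$-polarised abelian surfaces is of general type for $p\ge 17$, and Gritsenko and Sankaran [GS] lowered the bound to $p\ge 11$. We give a short proof of their theorem that uses no toroidal compactification, no classification of singularities and no intersection theory. It applies to any polarisation type $(1,t)$ for which there is a cusp form of weight 2, and so also gives general type for every $t>180$.

## 1. Methods

Write $\mathcal A_t$ for the moduli space of complex $(1,t)$-polarised abelian surfaces and $X$ for a smooth projective model. We use the pluricanonical forms of [GS], namely $gf^n\omega^{\otimes n}$. Here $f$ is a fixed cusp form of weight 2, $g$ is a modular form of weight $n$, and $\omega=d\tau_1\wedge d\tau_2\wedge d\tau_3$. The difficulty is to show that these forms have no poles on $X$.

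In [GS] this is checked on a partial resolution of a toroidal compactification. The argument depends on O'Grady's analysis of the singularities, his formula for the canonical class, and his calculations on five obstructing divisors. We know of no later proof. For prime $t$, the papers [S] and [E] likewise rest on explicit lists of singularities. The general criterion [GHS1, Theorem 1.1] assumes dimension at least 9 in order to have canonical singularities, so it does not apply.

We work instead on an unspecified resolution, with the symmetric differential
$$
s=f\cdot(d\tau_1\,d\tau_3-d\tau_2^2).
$$
Its discriminant is $\frac14f^3\omega^{\otimes2}$. Along any divisor $E\subset X$, the Schwarz lemma shows that only one entry of the $3\times3$ matrix of $s$ can have a pole, and that this pole is simple. Expanding the determinant then shows that $gf^n\omega^{\otimes n}$ is regular along $E$ whenever the restriction of $s$ to $E$ is degenerate. Degeneracy is easy to see at the boundary, on exceptional divisors and on branch divisors.

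Several ingredients are borrowed. The tensor $d\tau_1d\tau_3-d\tau_2^2$ is the classical holomorphic conformal structure (see [KO]). Bounding an invariant metric on a resolution by the Schwarz lemma is standard (see, for example, [C]). So is forcing a form of low weight to vanish on a Humbert surface by restricting it (see [W]). The model for Theorem 4.3 is Freitag's extension theorem for the canonical forms given by cusp forms of weight 3 [F]. Our contribution is the determinant argument.

Apart from resolution of singularities and textbook facts about modular and Jacobi forms, the proof quotes only Gritsenko's lifting theorem. The existence of $f$, which [GS] takes from [G], is deduced from that theorem in Section 2. A reader who grants it needs only the notation of that section and Sections 3 and 4.

## 2. Modular forms

The paramodular group $\Gamma_t$ is the stabiliser in $\mathrm{Sp}(4,\mathbf Q)$ of the lattice of column vectors $\Lambda=\mathbf Z\oplus t\mathbf Z\oplus\mathbf Z\oplus\mathbf Z$. We have $\mathcal A_t=\Gamma_t\backslash\mathbf H_2$, where
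$$
\mathbf H_2=\left\{Z=\begin{pmatrix}\tau_1&\tau_2\\ \tau_2&\tau_3\end{pmatrix}\ \middle|\ Y=\operatorname{Im}Z>0\right\}
$$
and the action is $\gamma Z=(AZ+B)(CZ+D)^{-1}$. Let $M_n(\Gamma_t)$ be the space of modular forms of weight $n$. We use two standard facts.

**(a)** The Satake compactification $\mathcal A_t^*=\operatorname{Proj}\bigoplus_n M_n(\Gamma_t)$ is a projective threefold containing $\mathcal A_t$ as a Zariski open subset [BB]. In particular $\dim M_n(\Gamma_t)$ grows like $n^3$ for sufficiently divisible $n$.

**(b)** If $g$ is a cusp form of weight $n$, the invariant function $\|g\|=|g|(\det Y)^{n/2}$ tends to zero at the boundary of $\mathcal A_t^*$, because $g$ decays exponentially on Siegel sets. In particular $\|g\|$ is bounded.

Put $q=e^{2\pi i\tau}$ and $\zeta=e^{2\pi iz}$. A weak Jacobi form of weight 2 and index $t$ is a holomorphic function $\phi(\tau,z)=\sum_{n\ge0,\,r\in\mathbf Z}c(n,r)q^n\zeta^r$ such that
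$$
\phi(-1/\tau,z/\tau)=\tau^2e^{2\pi itz^2/\tau}\phi(\tau,z),\qquad
\phi(\tau,z+\tau)=q^{-t}\zeta^{-2t}\phi(\tau,z). \tag{1}
$$
The coefficient $c(n,r)$ depends only on $4tn-r^2$ and on $\pm r \bmod 2t$. The form is a cusp form if $c(n,r)=0$ whenever $4tn\le r^2$. By [EZ, Theorem 9.3] the space of weak forms has dimension $\sum_{r=0}^t m_{2r+2}$, where $m_k=\dim M_k(\mathrm{SL}(2,\mathbf Z))$. Recall that $m_2=0$.

**Theorem 2.1.** [G, Theorem 3] *For every $t\ge1$, the space of Jacobi cusp forms of weight 2 and index $t$ injects into the space of cusp forms of weight 2 for $\Gamma_t$.* ∎

**Proposition 2.2.** *For every prime $p\ge11$, the group $\Gamma_{p^2}$ has a nonzero cusp form of weight 2.*

*Proof.* Put $t=p^2$. We count linear conditions, in the manner of [EZ]. A weak form $\phi$ is a cusp form if $c(n,r)=0$ for $0\le r\le t$ and $0\le n\le r^2/4t$.

The two conditions $c(0,0)=0$ and $c(0,1)=0$ follow from the others. To see this, assume the others and put $\phi_{a,b}(\tau)=q^{a^2}\phi\bigl(\tau,(a\tau+b)/p\bigr)$. By (1) this depends only on the integers $a,b$ modulo $p$, and
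$$
\phi_{a,b}(\tau+1)=\phi_{a,a+b}(\tau),\qquad \phi_{a,b}(-1/\tau)=\tau^2\phi_{b,-a}(\tau).
$$
Hence
$$
\sum_{a,b=0}^{p-1}\phi_{a,b}
=p\sum_{a=0}^{p-1}\ \sum_{n,\ p\mid r}c(n,r)\,q^{(a+r/2p)^2+(4tn-r^2)/4t}
=p\,c(0,0)+O(q)
$$
is a modular form of weight 2 for $\mathrm{SL}(2,\mathbf Z)$, and so $c(0,0)=0$. Then $\phi(\tau,0)=2c(0,1)+O(q)$ is another such form, and so $c(0,1)=0$.

The space of Jacobi cusp forms therefore has dimension at least
$$
d=1+\sum_{r=1}^t\left(m_{2r+2}-1-\left\lfloor\frac{r^2}{4t}\right\rfloor\right).
$$
The sequence $m_{2r+2}-1$ begins $0,0,0,0,1,0$ and increases by 1 when $r$ increases by 6. Since $t\equiv1 \bmod 6$, we get
$$
d=1+\frac{(t-1)(t-3)}{12}-\frac{(t+1)(2t+1)}{24}+\sum_{r=1}^t\left\{\frac{r^2}{4t}\right\},
$$
where braces denote fractional parts.

The multiples of $p$ contribute $(p+1)/8$ to the last sum. Up to sign modulo $2t$, the other values of $r$ are $j+2pk$ with $1\le j<p$ and $0\le k<p$. By the identity $\sum_{k=0}^{p-1}\{x+k/p\}=(p-1)/2+\{px\}$, each $j$ contributes $(p-1)/2+\{j^2/4p\}$. Thus
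$$
d=1+\frac{(p-1)(p-20)}{24}+\sum_{j=1}^{p-1}\left\{\frac{j^2}{4p}\right\}.
$$
This is positive for $p\ge19$. For $p=11,13,17$ the sum over $j$ is $15/4,\ 11/2,\ 7$, giving $d=1,3,6$. Now apply Theorem 2.1. ∎

## 3. Pluricanonical forms and the boundary

From now on $t$ is arbitrary and $f$ is a nonzero cusp form of weight 2 for $\Gamma_t$. Let $\mathcal A_t^\circ\subset\mathcal A_t$ be the smooth Zariski open set over which $\Gamma_t/\{\pm I\}$ acts freely. Take any projective resolution $\pi:X\to\mathcal A_t^*$ that is an isomorphism over $\mathcal A_t^\circ$, and put $X^\circ=\pi^{-1}(\mathcal A_t^\circ)$.

Since $d(\gamma Z)=\bigl((CZ+D)^{\top}\bigr)^{-1}dZ\,(CZ+D)^{-1}$, the tensors
$$
s=f\det(dZ)\qquad\text{and}\qquad \Omega_g=gf^n\omega^{\otimes n}\quad\bigl(g\in M_n(\Gamma_t)\bigr)
$$
are invariant. They descend to a holomorphic symmetric differential and a holomorphic $n$-canonical form on $X^\circ$. By Hartogs' theorem, $\Omega_g$ extends to $X$ if it extends across a general point of each divisor $E\subset X\setminus X^\circ$.

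Fix such an irreducible divisor $E$. Choose a small coordinate neighbourhood $U$ centred at a general point of $E$, identified with the unit polydisc by coordinates $z_1,z_2,z_3=u$, such that $U\setminus X^\circ=\{u=0\}$. On $U\setminus E$ we regard $Z$ as a multivalued holomorphic function. The matrix of $s$ in these coordinates is single-valued, and we write it as
$$
S=\begin{pmatrix}T&\beta\\ \beta^{\top}&\alpha\end{pmatrix},
$$
where $T$ is the $2\times2$ block belonging to $z_1,z_2$.

**Lemma 3.1.** *The entries of $T$ and $\beta$, and the function $u\alpha$, extend holomorphically across $E$. Moreover $T=O(\|f\|)$ near the centre of $U$.*

*Proof.* Let $h$ be a holomorphic map from the unit disc to $\mathbf H_2$, and put $Y_0=\operatorname{Im}h(0)$. The Schwarz lemma says that, in the operator norm,
$$
|Y_0^{-1/2}h'(0)Y_0^{-1/2}|\le2.
$$
Indeed, after replacing $h$ by $Y_0^{-1/2}(h-\operatorname{Re}h(0))Y_0^{-1/2}$ we have $h(0)=iI$. Then $(h-iI)(h+iI)^{-1}$ has norm less than 1, so its derivative $h'(0)/2i$ at the origin has norm at most 1.

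Apply this to discs in the $z_1$ and $z_2$ directions, and to the universal covers of punctured discs in the $u$ direction. For $W_j=Y^{-1/2}(\partial Z/\partial z_j)Y^{-1/2}$ we obtain
$$
|W_1|,\ |W_2|=O(1),\qquad |W_3|\le\frac1{|u|\log(1/|u|)}.
$$
The value of $s$ on $\sum\xi_j\,\partial/\partial z_j$ is $f\det Y\cdot\det(\sum\xi_jW_j)$, so $S_{jk}=O(\|f\|\,|W_j|\,|W_k|)$. As $\|f\|$ is bounded, this gives
$$
T=O(\|f\|)=O(1),\qquad \beta=o(|u|^{-1}),\qquad \alpha=o(|u|^{-2}).
$$
The extension statements follow from the Laurent expansions in $u$. ∎

**Proposition 3.2.** *If $\det T$ vanishes on $E$ and $g$ is a cusp form, then $\Omega_g$ extends across a general point of $E$.*

*Proof.* Write $\omega=J\,dz_1\wedge dz_2\wedge dz_3$ on a branch of $Z$. The matrix of $d\tau_1d\tau_3-d\tau_2^2$ in the coordinates $\tau_j$ has determinant $1/4$. Hence
$$
\tfrac14f^3J^2=\det S=\alpha\det T-\beta^{\top}\operatorname{adj}(T)\,\beta. \tag{2}
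$$
In particular $T$ is not identically zero on $U$. Write $T=u^mT_0$, with $m\ge0$ and $T_0$ holomorphic and not identically zero on $E$. Near a point of $E$ where $T_0\ne0$, Lemma 3.1 gives $u^m=O(\|f\|)$.

Now $u^{m+1}$ divides $\det T$. For $m=0$ this is the hypothesis, and for $m\ge1$ it holds because $2m\ge m+1$. Since $\alpha$ has at most a simple pole, both terms on the right of (2) are divisible by $u^m$. Therefore
$$
\det S=O(\|f\|).
$$
The coefficient of $\Omega_g$ in our coordinates is $gf^nJ^n$, and where $f\neq0$ it satisfies
$$
|gf^nJ^n|^2=\|g\|^2\left(\frac{|f|^2|J|^2}{\det Y}\right)^{n}=\|g\|^2\left(\frac{4\,|\det S|}{\|f\|}\right)^{n}.
$$
So the coefficient is bounded, and it extends by Riemann's theorem. ∎

**Corollary 3.3.** *If $\pi(E)$ lies in the boundary of $\mathcal A_t^*$ and $g$ is a cusp form, then $\Omega_g$ extends across a general point of $E$.*

*Proof.* By (b), $\|f\|\to0$ as $u\to0$. So $T$ vanishes on $E$ by Lemma 3.1, and Proposition 3.2 applies. ∎

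## 4. Elliptic fixed points

The remaining divisors lie over fixed points in $\mathbf H_2$. The stabiliser of a point in $\mathrm{Sp}(4,\mathbf R)$ is a copy of $\mathrm U(2)$. It acts on $\mathbf R^4=\mathbf C^2$ in the standard way, and it acts linearly, by the symmetric square, on the bounded model of $\mathbf H_2$ centred at that point. In particular the fixed locus of any element is a connected submanifold.

**Lemma 4.1.** *If the fixed locus $F\subset\mathbf H_2$ of an element $\gamma\in\Gamma_t$ is a surface, then $f$ vanishes on $F$.*

*Proof.* Let $\lambda,\mu$ be the eigenvalues of $\gamma$ in $\mathrm U(2)$. Exactly two of $\lambda^2,\lambda\mu,\mu^2$ equal 1, so $\{\lambda,\mu\}=\{1,-1\}$. Thus $\gamma$ is an involution whose eigenspaces $V_\pm\subset\mathbf Q^4$ are orthogonal symplectic planes. Make a rational symplectic change of basis, transporting $\Lambda$, $\Gamma_t$ and $f$, so that $\gamma=\operatorname{diag}(1,-1,1,-1)$. Then $F=\{\tau_2=0\}$, and $\mathrm{SL}(V_+)$ acts on $F$ by its usual action on $\tau_1$.

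Put $\Lambda_+=\Lambda\cap V_+$. Let $\delta\in\mathrm{SL}(\Lambda_+)$ be congruent to the identity modulo 2, and extend it by the identity on $V_-$. For $x\in\Lambda$ we have $x+\gamma x\in\Lambda_+$, and so
$$
\delta x-x=\tfrac12(\delta-1)(x+\gamma x)\in\Lambda_+.
$$
Hence all such $\delta$ belong to $\Gamma_t$.

For fixed $\tau_3$, the function $\tau_1\mapsto f(\operatorname{diag}(\tau_1,\tau_3))$ therefore has weight 2 for a conjugate of the principal congruence subgroup $\Gamma(2)\subset\mathrm{SL}(2,\mathbf Z)$. It is a cusp form, since $|f|\operatorname{Im}\tau_1$ is bounded by (b). The modular curve $X(2)$ has genus 0, so this cusp form is zero. ∎

**Proposition 4.2.** *If $\pi(E)$ meets $\mathcal A_t$, then $\det T$ vanishes on $E$.*

*Proof.* We may assume that $\pi(U)$ lies in a chart $G\backslash V$ of $\mathcal A_t$, where $G\subset\Gamma_t/\{\pm I\}$ is the finite stabiliser of a point of $\mathbf H_2$ and $V$ is a small bounded $G$-stable neighbourhood of that point. Substitute $u=v^{|G|}$. A branch of $Z$ with values in $V$ then becomes a single-valued bounded function of $(z_1,z_2,v)$, so it extends holomorphically across $v=0$. The extension still takes values in $V$, because $V\to G\backslash V$ is proper.

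Put $h(z_1,z_2)=Z(z_1,z_2,0)$. The substitution does not affect derivatives in $z_1$ and $z_2$, so $T|_E$ is the matrix of $h^*s$.

Since $\pi(E)$ misses $\mathcal A_t^\circ$, every value of $h$ is fixed by some nontrivial element of $G$. As $G$ is finite, the identity theorem shows that $h$ maps into the fixed locus $F$ of a single such element. If $\dim F\le1$, then $h^*s$ has rank at most 1. If $\dim F=2$, then $h^*s=0$ by Lemma 4.1. ∎

**Theorem 4.3.** *Let $t\ge1$ and let $f$ be a nonzero cusp form of weight 2 for $\Gamma_t$. For every $n\geq 1$ and every $g\in M_n(\Gamma_t)$, the form $gf^n\omega^{\otimes n}$ is holomorphic on $X$. Hence*
$$
h^0(X,nK_X)\ge\dim M_n(\Gamma_t),
$$
*and $\mathcal A_t$ is of general type.*

*Proof.* If $g$ is a cusp form, then $\Omega_g$ extends by Corollary 3.3 and Propositions 3.2 and 4.2. For arbitrary $g$, apply this to the cusp forms $g^Nf$. It shows that $\Omega_{g^Nf}=\Omega_g^N\,\Omega_f$ is holomorphic for every $N\ge0$. Since $\Omega_f\neq0$, the form $\Omega_g$ is meromorphic and has no poles.

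The map $g\mapsto\Omega_g$ is injective, which gives the inequality. General type follows from (a). ∎

**Theorem 4.4.** *For every prime $p\ge11$, the moduli space of abelian surfaces with a polarisation of type $(1,p^2)$ is of general type.*

*Proof.* Apply Theorem 4.3 to the form supplied by Proposition 2.2. ∎

Theorem 4.3 also recovers the explicit pluricanonical forms of [GS, Corollary 4.5], and its proof makes no use of the factorisation of $t$. The dimension formula for Jacobi forms is known to give a nonzero cusp form of weight 2 and index $t$ for all $t>180$ (see [GHS2, proof of Proposition 3.1]). It also gives one for the primes $t>71$ and $t=37,43,53,61,67$ (see [E, Section 2]). Theorems 2.1 and 4.3 therefore yield the following. The second case is the main result of [E]; we have not found the first in the literature.

**Corollary 4.5.** *The space $\mathcal A_t$ is of general type if $t>180$, or if $t\ge37$ is a prime other than $41$, $47$, $59$ and $71$.*
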